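\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ko}{\mathring{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\qed}{\hfill\rule{2.5mm}{2.5mm}\medskip}
\newcommand{\pf}[1]{\noindent{\it #1}:}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\par\nopagebreak\smallskip}
\newcommand{\rem}{\noindent{\bf Remark}: }

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cl}[prop]{Claim}
\newtheorem{cor}[prop]{Corollary}

\title{\bf Regularity of the blow-up surface and absence of characteristic points
for the cubic wave equation in three space dimensions}
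\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small {\bf Abstract}: We study the wave equation with nonlinearity $u^3$ or $|u|^3$ in three
space dimensions, with no symmetry, smallness or monotonicity assumption. We show that if a
solution is bounded from below in the backward light cone of a blow-up point, then the blow-up
surface is $C^1$ and spacelike near that point, and the solution converges in similarity variables
to a single Lorentz transform of the ODE solution. For $|u|^3$, this applies at every point, so that
the conclusion of the theorem of Caffarelli and Friedman holds for all classical data. Finally,
we prove that a global nonnegative solution with smooth compactly supported data either scatters
or behaves like a Lorentz transform of $\sqrt2/t$.}

\section{Introduction}

\subsection{The blow-up surface and known results}

This paper deals with the Cauchy problem
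\begin{equation}\label{equ}
\left\{
\begin{array}{l}
\partial_t^2u=\Delta u+f(u),\qquad f(u)=u^3\ \mbox{ or }\ f(u)=|u|^3,\\
u(0)=u_0,\quad \partial_tu(0)=u_1,
\end{array}
\right.
\end{equation}
where $x\in\R^3$, $u$ is real valued and $(u_0,u_1)\in C^3\times C^2(\R^3)$. The power $3$ is the
conformal exponent in this dimension. If $u_L$ is the free wave with the same data and $d\theta$ is
the uniform probability measure on $S^2$, then \eqref{equ} reads
\begin{equation}\label{duh}
u=u_L+\E\big(1_{t\ge0}f(u)\big),\qquad
\E F(x,t)=\int_0^\infty\!\!\int_{S^2}F(x+\lambda\theta,t-\lambda)\,\lambda\,d\theta\,d\lambda .
\end{equation}
The classical local theory (see John \cite{John} and Alinhac \cite{Ali}) provides a $C^2$ solution,
which depends continuously on the data on compact subsets of its domain. Either it is global, or its
maximal domain is
\[
D=\{(x,t)\;|\;0\le t<T(x)\}
\]
for a $1$-Lipschitz function $T$. In the second case we speak of a blow-up solution, and the graph
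of $T$ is its blow-up surface. Such a solution is unbounded in each of the cones
\[
{\cal C}_{x_0}=\{(x,t)\;|\;0\le t<T(x_0)-|x-x_0|\}.
\]
(Otherwise, Gronwall's lemma would show that the solution with data $(u,\partial_tu)(\eta)$ exists in
${\cal C}_{x_0}$ for small $\eta>0$, against the definition of $T(x_0)$.) We call $x_0$
{\it non characteristic} if $T(x)\ge T(x_0)-\delta|x-x_0|$ near $x_0$ for some $\delta<1$, and
{\it characteristic} otherwise.

In the similarity variables
\begin{equation}\label{defw}
w_{x_0}(y,s)=(T(x_0)-t)\,u(x,t),\qquad y=\frac{x-x_0}{T(x_0)-t},\qquad s=-\log(T(x_0)-t),
\end{equation}
the equation becomes
\begin{equation}\label{eqw}
\partial_s^2w=\operatorname{div}\big(\nabla w-(y\cdot\nabla w)y\big)-2w+f(w)-3\partial_sw
-2y\cdot\nabla\partial_sw .
\end{equation}
Multiplication by $\partial_sw$ gives the Lyapunov identity of Antonini and Merle \cite{AM} and of
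Merle and Zaag \cite{MZma}: for $C^2$ solutions on the closed unit ball,
\begin{equation}\label{lyap}
\begin{gathered}
\frac{d}{ds}E(w(s))=-\int_{|y|=1}(\partial_sw)^2,\\
E(w)=\int_{|y|<1}\Big(\frac{(\partial_sw)^2+|\nabla w|^2-(y\cdot\nabla w)^2}2+w^2-\frac{wf(w)}4\Big)dy .
\end{gathered}
\end{equation}
The Lorentz transforms of the ODE solution $\sqrt2/(T-t)$ are stationary for \eqref{eqw}. These are
the solitons
\[
\kappa(d,y)=\frac{\sqrt{2(1-|d|^2)}}{1+d\cdot y},\qquad d\in\R^3,\quad |d|<1 .
\]

Caffarelli and Friedman \cite{CF85}, \cite{CF86} proved that, for positive nonlinearities in dimension
at most three, the blow-up surface is $C^1$ and spacelike. In dimensions two and three, they need
conditions on the data which guarantee from the start that
\begin{equation}\label{CF}
u\ge0\quad\mbox{and}\quad\partial_tu\ge(1+c)|\nabla u|\quad\mbox{for some }c>0 .
\end{equation}
It is natural to ask whether these conditions can be removed.

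In one dimension, the question was settled by Merle and Zaag. They showed in \cite{MZjfa} and
\cite{MZcmp} that $T$ is $C^1$ near non characteristic points. In \cite{MZajm}, they proved that
characteristic points do occur for $|u|^{p-1}u$, but not where the solution is nonnegative, and never
for $|u|^p$. The reason is that a characteristic point carries at least two solitons, whose centers
obey a Toda system which forces their signs to alternate. The analysis extends to radial solutions away
from the origin \cite{MZbsm}.

Without symmetry, the literature on higher dimensions contains three kinds of results (see the survey
of Zaag \cite{Zaag}):
\begin{itemize}
\item[-] integral bounds on the blow-up rate, by Merle and Zaag \cite{MZma}, \cite{MZimrn} and by
Killip, Stovall and Vi\c{s}an \cite{KSV};
\item[-] stability theorems near ODE-type blow-up, by Merle and Zaag \cite{MZstab}, Donninger and
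Sch\"orkhuber \cite{DS}, Burtscher and Donninger \cite{BD}, Ostermann \cite{Ost}, and Kadar and Li
\cite{KL};
\item[-] constructions, with a prescribed spacelike surface (see \cite{CMZ}, \cite{KL} and their
references) or with a characteristic point \cite{MZpyr}.
\end{itemize}
They do not give the profile, or the regularity of $T$, for general data. For \eqref{equ}, two
difficulties stand out. The dissipation \eqref{lyap} only sees the boundary of the ball, and
\eqref{eqw} has infinitely many other stationary solutions when $f(u)=u^3$ \cite{BBMW}.

\subsection{Regularity of the blow-up surface and non existence of characteristic points}

Our main result is local, and its only hypothesis is a one-sided bound.

\begin{theo}[Regularity and profile under a lower bound]\label{th1}
Let $u$ be a blow-up solution of \eqref{equ} and let $x_0\in\R^3$. Assume that $u$ is bounded from
below in ${\cal C}_{x_0}$. Then:\\
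(i) Near $x_0$, the function $T$ is of class $C^1$ and semiconcave, and $|\nabla T|<1$. In
particular, $x_0$ is non characteristic.\\
(ii) As $s\to\infty$,
\[
\big\|w_{x_0}(s)-\kappa(\nabla T(x_0),\cdot)\big\|_{C^1(|y|\le1)}
+\|\partial_sw_{x_0}(s)\|_{C^0(|y|\le1)}\to0 .
\]
(iii) The inequalities \eqref{CF} hold in the intersection of $D$ with a neighborhood of
$(x_0,T(x_0))$.
\end{theo}

\rem The lower bound is necessary for (iii). It cannot be dropped from (i) either, since the
one-dimensional examples of \cite{MZajm} also solve \eqref{equ}.

\medskip

If $f(u)=|u|^3$, then $u\ge u_L$ by \eqref{duh}, so the hypothesis holds at every point. If in
addition $u_L\ge0$, then $u$ also solves the equation with $f(u)=u^3$. This answers the question above
for equation \eqref{equ}:

\begin{theo}[The Caffarelli--Friedman theorem for arbitrary data]\label{th2}
Let $f(u)=|u|^3$. For every blow-up solution, $T\in C^1(\R^3)$ and $|\nabla T|<1$ everywhere. There
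is no characteristic point, and (ii) of Theorem \ref{th1} holds for all $x_0$. The same is true for
$f(u)=u^3$ when $u\ge0$, in particular when $u_L\ge0$.
\end{theo}

\rem Thus the ODE profile, observed numerically in the radial case by Bizo\'n, Chmaj and Tabor
\cite{BCT}, is the only one for these solutions, up to Lorentz transformations. No genericity
assumption is made.

\medskip

For the odd nonlinearity, Theorem \ref{th1} may be applied to both $u$ and $-u$:

\begin{coro}[Singular points carry both signs]\label{cor3}
Let $f(u)=u^3$. If $x_0$ is characteristic, or if $T$ is not $C^1$ in any neighborhood of $x_0$, then
$\inf_{{\cal C}_{x_0}}u=-\infty$ and $\sup_{{\cal C}_{x_0}}u=+\infty$.
\end{coro}

\subsection{Global solutions and the threshold of blow-up}

Bizo\'n and Zengino\u{g}lu \cite{BZ} conjectured that radial solutions at the threshold between
scattering and blow-up behave like $\pm\sqrt2/t$. Solutions of this kind were constructed near
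$\sqrt2/t$ in \cite{DZ} and \cite{BD}, and in an explicit family by Duyckaerts and Negro \cite{DN}, who
conjectured that global solutions which do not scatter are asymptotically self-similar. Through the
conformal inversion, Theorem \ref{th1} gives the following non perturbative statement.

\begin{theo}[Global nonnegative solutions]\label{th4}
Let $f(u)=u^3$ and $u_0,u_1\in C_c^\infty(\R^3)$.\\
(i) If $u$ is global and nonnegative, then either
\begin{equation}\label{scat}
u(x,t)\le\frac{C}{(1+t)(1+|t-|x||)},
\end{equation}
or there exists $d$ with $|d|<1$ such that
\begin{equation}\label{thr}
t\,u(x,t)-\kappa(d,x/t)\to0\quad\mbox{as }t-|x|\to+\infty .
\end{equation}
(ii) Assume that $u_L\ge0$ for $t\ge0$ and $u_L\not\equiv0$, and let $u^a$ be the solution with data
$a(u_0,u_1)$. There exists $a^*\in(0,\infty)$ such that $u^a$ is global and satisfies \eqref{scat} for
$0\le a<a^*$, is global and satisfies \eqref{thr} for $a=a^*$, and blows up for $a>a^*$.
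\end{theo}

\rem Estimate \eqref{scat} gives $u\in L^4(\R^3\times\R_+)$, hence scattering. Part (ii) applies for
instance when $u_0=0$ and $0\not\equiv u_1\ge0$. We obtain the leading term predicted in \cite{BZ}, with
$d=0$ in the radial case, and we make no claim about the rate of convergence.

\subsection{Strategy of the proof}

Place the blow-up point at the origin of space-time. We first prove that
$|u|\le C(t^2-|x|^2)^{-1/2}$ in its backward cone. Next, we show that every limit of $u$ under
dilations and Lorentz transformations is zero or a soliton. At this stage, several solitons might
still drift toward the light cone, as they do at a characteristic point in one dimension.

We exclude this without modulation theory. The classification of limits implies that solutions of the
linearized equation grow at most like $|t|^{-2-\eps}$. Since $f$ is convex on $\R_+$, the pure second
derivatives of $u$ are supersolutions of that equation, up to a harmless error. They are therefore
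bounded from below by $-C|t|^{-2-\eps}$, whereas their natural size is $|t|^{-3}$. This gain forces $u$
to increase strictly in all causal directions. Hence \eqref{CF} becomes true before the blow-up time.

Several tools come from earlier work. The averaging of the boundary dissipation over the vertex of the
cone goes back to \cite{MZma} (see also \cite{KSV}). Hyperbolic variables in a cone were used by Tataru
\cite{Tat}. The principle that solutions without radiation are stationary is central in Duyckaerts,
Kenig and Merle \cite{DKM}. We implement it by unique continuation from infinity (compare \cite{ASS}),
with an iteration of exponential weights as in Froese and Herbst \cite{FH}. The propagation of
\eqref{CF} by the positivity of $\E$ is due to \cite{CF86}. Apart from the local theory and standard
Sobolev inequalities, the only result used without proof is the theorem of Chen, Li and Ou \cite{CLO}
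stated in Section \ref{sec3}. The proof relies on the conformal exponent, and we do not treat higher
powers.

\medskip

Section \ref{sec2} contains the upper bound, and Section \ref{sec3} the classification of limits. The
linearized equation and the monotonicity are the subject of Section \ref{sec4}. Theorems \ref{th1} and
\ref{th4} are proved in Section \ref{sec5}. Two technical lemmas are left to the appendices.

\section{A Lorentz invariant upper bound}\label{sec2}

In this section, $u$ is any blow-up solution of \eqref{equ}. No sign condition is needed.

\subsection{Notation and a truncation}

We write $X=(x,t)$ and $\Box=\partial_t^2-\Delta$. The gradient in $X$ is $\partial$, and
$\partial_\nu=\nu\cdot\partial$ for $\nu\in\R^4$. For $Z=(z,t')$, let
$K(Z)=\{t\le t'-|x-z|\}$.

We fix a point of the blow-up surface and translate it to the origin. Then $T(0)=0$, and the data are
given at some time $-T_0<0$. We set $K=K(0)$ and $K_*=K((0,1))$, and we denote by $\Ko$ the interior of
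$K$.

Choose $t_*\in(-T_0,0)$ with $K_*\cap\{-T_0\le t\le t_*\}\subset D$. Let $\chi(t)\in[0,1]$ be smooth,
equal to $0$ near $-T_0$ and to $1$ for $t\ge t_*$. Until the end of Subsection \ref{sub52}, we replace
$u$ by $\chi u$, extended by zero, and we add $\{t<-T_0\}$ to $D$. On $D_*=D\cap K_*$, we then have
\begin{equation}\label{trunc}
u=u^*+\E f(u),\qquad\Box u=f(u)+h .
\end{equation}
Here $u^*\in C^2(K_*)$ and $h\in C^0(K_*)$ vanish for $t\le-T_0$, and $h=0$ for $t\ge t_*$. Indeed, in
terms of the original solution,
$u^*=u_L+(\chi-1)u+\E(1_{t\ge-T_0}(f(u)-f(\chi u)))$ for $t\ge-T_0$, and this only involves its values for
$t\le t_*$.

On $K$, let $\tau(X)=(t^2-|x|^2)^{1/2}$. We have
\begin{equation}\label{tau}
\tau(x+\lambda\theta,t-\lambda)^2=\tau(x,t)^2+2\lambda(|t|-x\cdot\theta).
\end{equation}
Since $\int_{S^2}(|t|-x\cdot\theta)^{-b/2}d\theta\le C|t|^{-b/2}$ for $0\le b<2$, it follows that
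\begin{equation}\label{Eab}
\E\big(|t|^{-a}\tau^{-b}\big)\le C|t|^{2-a-b}\ \mbox{ in }\Ko,\qquad
\mbox{if }0\le b<2\mbox{ and }a+\tfrac b2>2 .
\end{equation}

Let $G$ be the group of maps $A=\ell L$, where $\ell>0$ and $L$ is a Lorentz transformation preserving
$K$. It acts transitively on $\Ko$. We put
\[
u_A(X)=\ell\,u(AX),\qquad\mbox{so that}\qquad\tau u_A=(\tau u)\circ A .
\]
The measure $\lambda\,d\theta\,d\lambda$ on the light cone is Lorentz invariant, hence
$u_A=u_A^*+\E f(u_A)$. If $\|A\|$ is the Euclidean operator norm, the explicit form of a boost gives
\begin{equation}\label{normA}
\ell\le\|A\|,\qquad|t(AX)|\ge\tfrac12(|t|-|x|)\,\|A\|\quad\mbox{for }X\in K .
\end{equation}
Our base point is $P=(0,-1)$.

\subsection{The flux through backward light cones}

For $Z=(z,t')$ and a $C^1$ function $U$, we define
$g_Z(\lambda,\theta)=\lambda U(z+\lambda\theta,t'-\lambda)$ and $\Lambda_ZU=U+(X-Z)\cdot\partial U$.
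On $\partial K(Z)$, we have $\partial_\lambda g_Z=\Lambda_ZU$. The flux is
\[
\F(U,Z)=\int_0^\infty\|\partial_\lambda g_Z(\lambda)\|_{L^2(S^2)}^2\,\lambda\,d\lambda
=\E\big[(\Lambda_ZU)^2\big](Z).
\]
The second expression shows that $\F(U_A,Z)=\F(U,AZ)$.

\begin{lem}[Uniform bound on the flux]\label{lemflux}
There exists $C_0$ such that $\F(u,Z)\le C_0$ for all $Z\in D_*$.
\end{lem}

\pf{Proof} The part of the cone where $t\le t_*$ gives a bounded contribution. If $t'>t_*$, define $w$ by
\eqref{defw} with vertex $Z$. For $|y|=1$ and $\lambda=e^{-s}$, we have
$\partial_sw=-\lambda\partial_\lambda g_Z$. By \eqref{lyap}, the remaining part of $4\pi\F(u,Z)$ equals
\[
E\big(w(-\log(t'-t_*))\big)-\lim_{s\to\infty}E(w(s)).
\]
The first term is bounded uniformly in $Z$, since $u$ and $\partial u$ are bounded on
$K_*\cap\{t=t_*\}$. The limit is zero, since $u$ is $C^1$ near $Z$.\qed

\subsection{Pointwise bound and compactness}

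\begin{prop}[Upper bound in every backward cone]\label{propbound}$ $\\
(i) There exists $C$ such that $|u(X)|\le C/\tau(X-Z)$ for all $Z\in D_*\cup\{0\}$ and all $X$ in the
interior of $K(Z)$.\\
(ii) The family $(u_A)_{A\in G}$ is equicontinuous at $P$.
\end{prop}

We deduce this from the following consequence of the flux bound.

\begin{cl}\label{clflux}
Let $U\in C^1(\Ko)$ satisfy $\F(U,Z)\le C_0$ for all $Z\in\Ko$. With constants independent of $U$:\\
(a) $\|U\|_{H^1(\Omega)}\le C(\Omega)$ for every open set $\Omega\Subset\Ko$.\\
(b) For some absolute $\rho_0>0$ and all $X$ with $|X-P|\le\rho_0$, the function
$m_X(\lambda)=\|g_X(\lambda)\|^2_{L^2(S^2)}$ satisfies
\[
\int_0^\rho m_X(\lambda)\frac{d\lambda}\lambda\le C\rho\quad(\rho\le\rho_0),\qquad
m_X(\lambda)\le C(1+\log\lambda)\quad(\lambda\ge1).
\]
\end{cl}

\pf{Proof of Proposition \ref{propbound}} (i) The case $Z=0$ follows from the case $Z\in D_*$ by a
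limit. Take $Z\in D_*$ and move it to the origin, for this part of the proof only. Then
$M=\sup_K\tau|u|$ is finite, and $M=\sup_{A\in G}|u_A(P)|$. Claim \ref{clflux} applies to each $U=u_A$.

For $|X-P|\le\rho_0$, we have $|U|\le CM(1+\lambda)^{-1/2}$ on $\partial K(X)$, by \eqref{tau}. The
contribution of $\lambda\notin[\rho,1/\rho]$ to $\E f(U)(X)$ is therefore bounded by
\begin{equation}\label{tails}
CM\int_{\lambda\notin[\rho,1/\rho]}\frac{m_X(\lambda)}{\sqrt{1+\lambda}}\frac{d\lambda}\lambda
\le M\eps(\rho),
\end{equation}
where $\eps(\rho)\to0$ as $\rho\to0$, uniformly in $U$ and $X$. Call $I_\rho(X)$ the contribution of
$\lambda\in[\rho,1/\rho]$. Functions in $H^1(\R^4)$ have $L^3$ traces on compact pieces of
hypersurfaces, so (a) gives $|I_\rho|\le C(\rho)$. Finally, $|u_A^*(P)|\le\sup\tau|u^*|\le C$. Choosing
$\rho$ with $\eps(\rho)\le1/2$, we get $M\le C+M/2$, where $C$ does not depend on $Z$.

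(ii) By (i) and (a), the functions $f(u_A)$ are bounded in $H^1_{\rm loc}(\Ko)$. The function $I_\rho$ is
the convolution of $f(u_A)$ with a fixed compactly supported measure. This measure belongs to
$H^{-1}(\R^4)$ by the trace theorem, and translations are continuous in that space. Hence the functions
$I_\rho$ are equicontinuous at $P$. So are the functions $u_A^*$: by \eqref{normA}, they vanish near $P$
when $\|A\|$ is large, and they are uniformly Lipschitz there otherwise. Since \eqref{tails} is uniformly
small, (ii) follows.\qed

\pf{Proof of Claim \ref{clflux}} For $\zeta\in\R^3$ with $1/8\le|\zeta|\le1/4$, put
\[
\Lambda^\zeta U=U+(x-\zeta)\cdot\nabla U-|x-\zeta|\partial_tU .
\]
On $\partial K(Z)$ with $Z=(\zeta,t')$, we have $\Lambda^\zeta U=\Lambda_ZU$ and
$\lambda\,d\theta\,d\lambda=dx/(4\pi|x-\zeta|)$. Let $|X-P|\le\rho_0$ and $\rho\le2\rho_0$, with $\rho_0$
small. The ball $B_\rho=B(X,\rho)\subset\R^4$ is swept out by these cones as $t'$ runs over an interval of
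length $4\rho$, and their vertices lie in $\Ko$. Integrating the flux bound in $t'$, we find
$\int_{B_\rho}|\Lambda^\zeta U|^2\le C\rho$.

Take $\zeta=e_1/4,\ -e_1/4,\ e_2/4,\ e_3/4,\ e_1/8$. At $x=0$, the five linear forms
$U-\zeta\cdot\nabla U-|\zeta|\partial_tU$ in $(U,\partial U)$ are independent. They remain so near $x=0$,
and therefore
\begin{equation}\label{morrey}
\int_{B_\rho}\big(U^2+|\partial U|^2\big)\le C\rho .
\end{equation}
The hypothesis is invariant under $G$, so (a) follows by a covering argument.

By \eqref{morrey} and Poincar\'e's inequality, the averages of $U$ on $B_\rho$ and $B_{\rho/2}$ differ by
at most $C\rho^{-1/2}$. Summing over dyadic radii, we see that the average on $B_\rho$ is
$O(\rho^{-1/2})$. Using Poincar\'e's inequality again, we get $\int_{B_\rho}U^2\le C\rho^3$. The rescaled
trace inequality on the Lipschitz graph $\partial K(X)$ now gives, for $\rho\le\rho_0$,
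\[
\int_0^\rho m_X(\lambda)\,d\lambda\le C\int_{B_{2\rho}}\big(\rho^{-1}U^2+\rho|\partial U|^2\big)\le C\rho^2 .
\]
A dyadic sum yields the first estimate in (b). Moreover, $m_X(\lambda_0)\le C$ for some
$\lambda_0\in[\rho_0/2,\rho_0]$. By the Cauchy--Schwarz inequality,
$\|g_X(\lambda)-g_X(\lambda_0)\|^2_{L^2}\le C_0\log(\lambda/\lambda_0)$ for $\lambda\ge1$, and the second
estimate follows.\qed

\section{Classification of the limits at the vertex}\label{sec3}

From here to the end of Subsection \ref{sub52}, we assume that
\begin{equation}\label{H}
K\setminus\{0\}\subset D\qquad\mbox{and}\qquad u\ge-C\ \mbox{ on }K\setminus\{0\}.
\end{equation}
The first condition will be removed in Subsection \ref{sub53}. Together with Lemma \ref{lemflux} and
Fatou's lemma, it gives $\F(u,0)<\infty$.

\subsection{Formulation in hyperbolic variables}

The set $\HH=\{\omega\in K\;|\;\tau(\omega)=1\}$ is the hyperbolic space of dimension $3$. In polar
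coordinates about $P$, we have $\omega=(\theta\sinh r,-\cosh r)$. We write points of $\Ko$ as
$X=e^{-s}\omega$, and we define
\[
v(s,\omega)=\tau u(X)=e^{-s}u(e^{-s}\omega).
\]
This $s$ is not the one in \eqref{defw}. Note that $|t|\pm|x|=e^{-s\pm r}$ and $v\sinh r=|x|u$. The group
$G$ acts by translations in $s$ and isometries of $\HH$, and
$\tau^3\Box u=(\partial_s^2-\Delta_\HH-1)v$.

Let $M_r\Phi(s,\omega)$ be the average of $\Phi(s,\cdot)$ over the sphere of center $\omega$ and radius
$r$. The cone $\partial K(P)$ is $\{s=-r\}$, and $\lambda=e^r\sinh r$ on it. A change of variables gives,
first at $P$ and then everywhere by invariance,
\[
\tau\,\E(\tau^{-3}\Phi)=\RR\Phi,\qquad\mbox{where}\quad
\RR\Phi(s,\omega)=\int_0^\infty\sinh r\;M_r\Phi(s-r,\omega)\,dr .
\]
Thus \eqref{trunc} becomes
\begin{equation}\label{eqv}
v=v^*+\RR f(v),\qquad|v^*|\le Ce^{-s},\qquad v=v^*=0\ \mbox{ for }r>s+C .
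\end{equation}

We apply the results of Section \ref{sec2} to all the $u_A$. They show that $v$ is bounded and uniformly
continuous on $\R\times\HH$, and that it is bounded in $H^1$ on unit balls. They also show that
\begin{equation}\label{sph}
\sinh^2r\;M_r(v^2)\le C(1+r),\qquad\sinh r\;M_r(v^2)\le C(1+r)e^{-r}
\end{equation}
everywhere and for all $r>0$, and that $\psi=v\sinh r$, in polar coordinates about any point, satisfies
\begin{equation}\label{flux2}
\int_1^\infty\Big\|\frac d{dr}\big[\psi(s-r,r,\cdot)\big]\Big\|_{L^2(S^2)}^2dr\le C\quad\mbox{for all }s .
\end{equation}

Let $\A$ be the set of locally uniform limits of sequences $v(s+s_n,L_n\omega)$, where $s_n\to+\infty$
and the $L_n$ are isometries of $\HH$. Every such sequence has a convergent subsequence, and $\A$ is
invariant under $G$. Each $V\in\A$ inherits the bounds just listed, including \eqref{sph} and
\eqref{flux2}. By \eqref{H}, \eqref{eqv}, \eqref{sph} and dominated convergence,
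\begin{equation}\label{eqV}
V\ge0,\qquad V=\RR(V^3),\qquad(\partial_s^2-\Delta_\HH-1)V=V^3 ,
\end{equation}
where the last equation holds in the sense of distributions.

In these variables, the solitons are $Q_\omega=\sqrt2/\cosh\dist(\cdot,\omega)$. More precisely,
\begin{equation}\label{Ud}
Q_\omega=\tau U_d,\qquad\mbox{where}\quad U_d(x,t)=\frac{\sqrt{2(1-|d|^2)}}{d\cdot x-t}
\quad\mbox{and}\quad\omega=-\frac{(d,1)}{\sqrt{1-|d|^2}} .
\end{equation}

\subsection{Limits are solitons}

\begin{prop}[Classification of the limits]\label{proplim}
Every $V\in\A$ is either $0$ or $Q_\omega$ for some $\omega\in\HH$.
\end{prop}

The proof uses three lemmas. If $Y$ is a spherical harmonic, we write $\psi_Y=\int_{S^2}\psi Y\,d\theta$.

\begin{lem}[Limits do not radiate]\label{lemrad}
Let $V\in\A$ and $\Psi=V\sinh r$, in polar coordinates about any point. Then
\[
|\partial_s\Psi_Y|+|\partial_r\Psi_Y|\le C(Y)(1+r)e^{-r}\quad\mbox{for }r>1,
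\]
where $C(Y)$ depends neither on $V$ nor on the center. For $Y=1$, we also have
$(\partial_s+\partial_r)\Psi_Y\ge0$ for $r>0$.
\end{lem}

\begin{lem}[Smallness implies exponential decay]\label{lemdec}
For each $\beta\in(0,1)$, there exists $\delta(\beta)\in(0,1)$ with the following property. Let $z$ and
$\varrho$ be continuous on $\R\times\HH$, with $0\le z\le|V|$ for some $V\in\A\cup\{v\}$. Assume that
$\varrho(s-r,\omega')\ge\varrho(s,\omega)-r$ whenever $\dist(\omega,\omega')=r$, and that
\[
z\le Ce^{-\beta\varrho}+\RR(z^3),\qquad z\le\delta(\beta)\ \mbox{ on }\{\varrho\ge0\}.
\]
Then $ze^{\beta\varrho}$ is bounded.
\end{lem}

\begin{lem}[Unique continuation from infinity]\label{lemuc}
Let $\psi$ be continuous on $\R\times(0,\infty)\times S^2$, and bounded in
$H^1((s,s+1)\times I\times S^2)$ uniformly in $s$ for each $I\Subset(0,\infty)$. Assume that
\[
\Big(\partial_s^2-\partial_r^2-\frac{\Delta_\theta}{\sinh^2r}\Big)\psi=q\psi,\qquad
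|q|\le Ce^{-r},\qquad\|\psi(s,r)\|_{L^2(S^2)}^2\le C(1+r),
\]
and that $|\psi_Y|+|\partial_s\psi_Y|+|\partial_r\psi_Y|\le C(Y)(1+r)e^{-r}$ for $r>1$ and every $Y$. Then
$\psi=0$.
\end{lem}

Lemmas \ref{lemdec} and \ref{lemuc} are proved in Appendices \ref{appdec} and \ref{appuc}. We derive the
proposition first, and return to Lemma \ref{lemrad} afterwards.

\medskip

\pf{Proof of Proposition \ref{proplim}} There are four steps.

\step{Step 1: Decay along one backward cone}
We claim that $V(-r,r,\theta)\to0$ as $r\to\infty$, uniformly in $\theta$. Otherwise, uniform continuity
gives $\delta>0$, a sequence $r_j\to\infty$, and caps of $S^2$ of measure at least $ce^{-2r_j}$ on which
$V(-r_j,r_j,\cdot)\ge\delta$. Fix $b>0$ with $e^{-b}\sup V\le\delta/2$. On these caps,
\[
\Psi(-r_j,r_j)-\Psi(b-r_j,r_j-b)\ge\tfrac\delta2\sinh r_j .
\]
The $L^2(S^2)$ norm of the left-hand side is thus bounded from below. By \eqref{flux2}, it tends to zero,
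a contradiction.

\step{Step 2: Decay at infinity, uniformly in time}
By Lemma \ref{lemrad} with $Y=1$, the function $\sinh r\,M_rV(s,\omega)$ has a limit $\gamma(\omega)$ as
$r\to\infty$, and this limit does not depend on $s$. Moreover,
\begin{equation}\label{gamma}
0\le\gamma(\omega)-\sinh r\;M_rV(s,\omega)\le C(1+r)e^{-r},
\end{equation}
where the first inequality holds for $r>0$ and the second for $r\ge1$. From $V=\RR(V^3)$ and Jensen's
inequality on the spheres of radius $r\in[R,R+1]$, we get for all $R\ge1$ and all $(s,\omega)$
\[
V(s,\omega)\ge\frac{\big(\gamma(\omega)-C(1+R)e^{-R}\big)_+^3}{\sinh^2(R+1)} .
\]
Take $s=-\dist(\omega,P)$ and use Step 1. Since $R$ is arbitrary, $\gamma(\omega)\to0$ as
$\omega\to\infty$.

The first inequality in \eqref{gamma} for small $r$, together with uniform continuity, now shows that
$\sup_sV(s,\omega)\to0$ as $\omega\to\infty$. Lemma \ref{lemdec} applies with $z=V$, $\beta=1/2$ and
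$\varrho=r-R$ for large $R$. It gives
\begin{equation}\label{Vdec}
V\le Ce^{-r/2}.
\end{equation}

\step{Step 3: $V$ is stationary}
For $b\in\R$, let $V^b(s,\omega)=V(s+b,\omega)$ and $\psi=(V^b-V)\sinh r$. By \eqref{eqV}, $\psi$ solves
the equation of Lemma \ref{lemuc} with $q=(V^b)^2+V^bV+V^2$, and $q\le Ce^{-r}$ by \eqref{Vdec}. The
other hypotheses follow from the local $H^1$ bound, \eqref{sph} and Lemma \ref{lemrad}. Hence $V^b=V$.

\step{Step 4: Identification of $V$}
Assume that $V\not\equiv0$. The identity $V=\RR(V^3)$ now reads
\[
V(\omega)=\int_\HH\frac{V(\omega')^3}{4\pi\sinh\dist(\omega,\omega')}\,d\omega',
\]
so $V>0$. Also $V\in L^4(\HH)$, by \eqref{sph} and \eqref{Vdec}.

We use a classical lifting to $\R^4$ (see for instance \cite{MS}). In the half-space model
$\omega=(\xi,z)\in\R^2\times(0,\infty)$, the volume is $z^{-3}d\xi\,dz$, and
$2zz'\cosh\dist(\omega,\omega')=|\xi-\xi'|^2+z^2+z'^2$. Therefore
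\[
\frac1{4\pi^2}\int_0^{2\pi}\frac{d\alpha}{|\xi-\xi'|^2+z^2+z'^2-2zz'\cos\alpha}
=\frac1{4\pi zz'\sinh\dist(\omega,\omega')} .
\]
For $(\xi,\zeta)\in\R^2\times\R^2$, put $W(\xi,\zeta)=V(\xi,|\zeta|)/|\zeta|$. It follows that
$W=(4\pi^2|\cdot|^2)^{-1}*W^3$, and $\int_{\R^4}W^4=2\pi\int_\HH V^4<\infty$. We now use the following
case of the theorem of Chen, Li and Ou \cite{CLO}:

\smallskip
{\it Every positive solution $W\in L^4_{\rm loc}(\R^4)$ of $W=(4\pi^2|\cdot|^2)^{-1}*W^3$ has the form
$W(p)=2\sqrt2\,b/(b^2+|p-p_0|^2)$, with $b>0$ and $p_0\in\R^4$.}
\smallskip

\noindent Since $W$ is radial in $\zeta$, we have $p_0=(\xi_0,0)$. This means that $V=Q_\omega$ with
$\omega=(\xi_0,b)$.\qed

\pf{Proof of Lemma \ref{lemrad}} By invariance, we take $P$ as the center. Write $V=\lim v_n$, where
$v_n=\tau u_{A_n}$, $A_n=\ell_nL_n$ and $\ell_n\to0$. By \eqref{H}, $u$ is bounded on $K$ away from the
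origin. If $\|A_n\|$ does not tend to $0$, then \eqref{normA} shows that $V=0$. We may thus assume that
$\|A_n\|\to0$.

If $Y$ has degree $k$, then $\psi_n=(v_n\sinh r)_Y$ satisfies
$(\partial_s^2-\partial_r^2)\psi_n=S_n+S_n^*$, with
\[
S_n=-\frac{k(k+1)}{\sinh^2r}\psi_n+\sinh r\,f(v_n)_Y,\qquad
S_n^*=\sinh r\,\big((\tau^3h)\circ A_n\big)_Y .
\]
By \eqref{sph}, $|S_n|\le C(Y)(1+r)e^{-r}$ for $r\ge1$, and for all $r>0$ when $k=0$. Let $(s,r)$ vary in a
compact set. We integrate along the two characteristics.

Since $u$ vanishes in the far past,
\begin{equation}\label{in}
(\partial_s+\partial_r)\psi_n(s,r)=\int_0^\infty(S_n+S_n^*)(s-a,r+a)\,da .
\end{equation}
The contribution of $S_n^*$ is at most
$C\RR(|\tau^3h|\circ A_n)(s+r,P)\le C\ell_ne^{-s-r}\sup\E|h|$, which tends to $0$. When $Y=1$, dominated
convergence and $V\ge0$ show that the limit of \eqref{in} is nonnegative.

Along the ray $(s+a,r+a)$, $a\ge0$, the quantity $|t|+|x|=e^{r-s}$ is constant and $|t|-|x|\to0$. For large
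$n$, the map $A_n$ sends this ray into $\{t>t_*\}$, so that $S_n^*=0$ on it. As $u$ is $C^1$ on
$K\setminus\{0\}$, we obtain
\begin{equation}\label{out}
(\partial_s-\partial_r)\psi_n(s,r)=-2\big(\lambda\partial_\lambda g^n\big)_Y\Big|_{\lambda=e^{r-s}/2}
-\int_0^\infty S_n(s+a,r+a)\,da ,
\end{equation}
where $g^n(\lambda,\theta)=\lambda u_{A_n}(\lambda\theta,-\lambda)$. Let
$g_0(\lambda,\theta)=\lambda u(\lambda\theta,-\lambda)$. The flux density is invariant under $G$ and
$\F(u,0)<\infty$. So, for each $R$,
\[
\int_0^R\|\partial_\lambda g^n\|_{L^2}^2\,\lambda\,d\lambda
\le\int_0^{2R\|A_n\|}\|\partial_\lambda g_0\|_{L^2}^2\,\lambda\,d\lambda\to0 .
\]
Hence the first term on the right of \eqref{out} tends to $0$ in $L^2_{\rm loc}(ds\,dr)$. The lemma follows
by passing to the limit in \eqref{in} and \eqref{out} in the sense of distributions.\qed

\subsection{Location of the solitons and size of the solution}

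\begin{cor}\label{corloc}$ $\\
(i) For all $\eps,\delta\in(0,1)$, there exists $C$ such that $|v(s,\omega)|\ge\delta$ implies
$r<\eps s+C$.\\
(ii) For all large $s$, there exists $\omega$ with $v(s,\omega)\ge1$.\\
(iii) For all $\eps>0$, we have $|u|\le C_\eps|t|^{-1-\eps}$ on $K\setminus\{0\}$.
\end{cor}

\pf{Proof} Proposition \ref{proplim} and a compactness argument give the following fact. For
$\delta\in(0,1)$ and $N\ge1$, there exists $s_1\ge0$ such that
\begin{equation}\label{track}
\begin{array}{l}
\mbox{if $s\ge s_1$ and $|v(s,\omega)|\ge\delta$, then there exists $\omega'$ with}\\
\cosh\dist(\omega,\omega')\le\sqrt2/\delta\ \mbox{ and }\ v(s',\omega')\ge1\mbox{ for }|s'-s|\le N.
\end{array}
\end{equation}

(i) Apply \eqref{track} repeatedly, going back in time by $N$ at each step, until the time is less than
$s_1$. Each step moves the point by at most $C(\delta)$. The last point satisfies $r\le s_1+C$, by
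\eqref{eqv}. It suffices to take $N\ge C(\delta)/\eps$.

(ii) Let $\delta=\delta(2/3)$, as in Lemma \ref{lemdec}. If $|v|\ge\delta$ at some point with $s\ge s_1$,
we iterate \eqref{track} forward in time and obtain (ii). If not, Lemma \ref{lemdec} with $z=|v|$ and
$\varrho=s-s_1$ gives $|u|\le C\tau^{-1/3}$. Since $|t|\le T_0$ on the support of $u$, we have
$|u|^3\le C|t|^{-8/5}\tau^{-1}$. Then $|u|\le C|t|^{-3/5}$, by \eqref{trunc} and \eqref{Eab}. Using
\eqref{trunc} once more, we find $|u|\le C+C\int_0^{T_0}\lambda^{-4/5}d\lambda$. This is impossible, as $u$
is unbounded in $\Ko$.

(iii) Let $\eps<1/3$ and $\beta=1-\eps$. By (i) and \eqref{eqv}, Lemma \ref{lemdec} applies with $z=|v|$
and $\varrho=r-\eps s-C$. As $r\le s+C$ on the support of $v$, we get $|v|\le Ce^{-r+2\eps s}$. Hence
$|u|\le C|t|^{-1}\tau^{-2\eps}$. By \eqref{trunc} and \eqref{Eab}, $|u|\le C|t|^{-1-6\eps}$ in $\Ko$, and
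by continuity on $K\setminus\{0\}$.\qed

\section{The linearized equation and monotonicity in causal directions}\label{sec4}

The goal of this section is the following statement. It is essential that it holds up to the lateral
boundary of the cone.

\begin{prop}[Strict monotonicity near the vertex]\label{propmon}
For $X\in K\setminus\{0\}$ with $|t|$ small enough,
\[
u\ge|t|^{-3/4}\qquad\mbox{and}\qquad\partial_tu-|\nabla u|\ge|t|^{-3/2}.
\]
\end{prop}

\subsection{Growth of solutions of the linearized equation}

\begin{lem}\label{lemlin}
Let $2<a\le4$ and $\eps\ge0$, and assume that $|u|\le C|t|^{-1-\eps}$ on $K\setminus\{0\}$. Let
$\zeta\ge0$ be continuous on $K\setminus\{0\}$ and vanish for $t\le-T_0$. If
\begin{equation}\label{sub}
\zeta\le C|t|^{-a}+\E(3u^2\zeta),
\end{equation}
then $\zeta\le C'|t|^{-a-8\eps}$.
\end{lem}

\pf{Proof} Put $\mu=a-1>1$ and
\[
\RR_\mu\Phi(s,\omega)=\int_0^\infty e^{-\mu r}\sinh r\;M_r\Phi(s-r,\omega)\,dr .
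\]
This is the integral of $\Phi$ against a finite measure.

\step{Step 1: A supersolution}
Let $Q=Q_P$. The elementary identity $\E(6t^{-4})=t^{-2}$ means that $\RR_1(3Q^4)=Q^2$. Hence the
continuous function $Q^2-\RR_\mu(3Q^4)$ is positive everywhere. Besides, $\RR_\mu(3Q^2)$ is bounded, and it
is at most $1/2$ outside a compact subset of $\HH$. For small $\delta>0$, we therefore have
\[
\RR_\mu\big(3V^2(V^2+\delta)\big)\le V^2+\delta/2
\]
when $V=Q$. By invariance and Proposition \ref{proplim}, this holds for all $V\in\A$.

Let $\Phi=v^2+\delta$. By compactness, there exist $s_1$ and $\vartheta<1$ such that
\begin{equation}\label{super}
\RR_\mu(3v^2\Phi)\le\Phi-\delta/4\le\vartheta\Phi\qquad\mbox{for all }s\ge s_1\mbox{ and all }\omega .
\end{equation}

\step{Step 2: A bound in terms of $\tau$}
The function $z=\tau^a\zeta$ satisfies $z\le C+\RR_\mu(3v^2z)$, because $\tau\le|t|$. The quantity
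$N(S)=\sup_{s\le S}z/\Phi$ is finite, since $\{s\le S,\ t\ge-T_0\}$ is compact in $\Ko$. For $S\ge s_1$,
\eqref{super} gives
\[
N(S)\le\max\big(N(s_1),\ C/\delta+\vartheta N(S)\big).
\]
So $N(S)$ is bounded, that is, $\zeta\le C\tau^{-a}$.

\step{Step 3: From $\tau$ to $|t|$}
Suppose that $\zeta\le C|t|^{-c}\tau^{-b}$, with $c\ge0$, $b>0$ and $b+c\ge a$. Let $b_1=\min(b,1)$. By
\eqref{tau}, we have $\tau\ge\tau(X)$ on $\partial K(X)$. Thus \eqref{sub} and \eqref{Eab} give, for
$|t|\le T_0$,
\[
\zeta\le C|t|^{-a}+C\tau^{b_1-b}\,\E\big(|t|^{-2-2\eps-c}\tau^{-b_1}\big)
\le C|t|^{-(c+b_1+2\eps)}\tau^{-(b-b_1)} .
\]
Starting from $(c,b)=(0,a)$, we reach $b=0$ after at most four iterations.\qed

\subsection{A one-sided bound on second derivatives}

\begin{lem}[Almost convexity]\label{lemconv}
For all $\eps>0$ and $\nu\in\R^4$, we have $\partial_\nu^2u\ge-C_\eps|\nu|^2|t|^{-2-\eps}$ on
$K\setminus\{0\}$.
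\end{lem}

\pf{Proof} Take $|\nu|=1$. We write $\zeta\preceq|t|^{-a}$ if $\zeta\le C_\eps|t|^{-a-\eps}$ for every
$\eps>0$. By Corollary \ref{corloc}, $|u|\preceq|t|^{-1}$. Differentiating \eqref{trunc}, we get
\begin{equation}\label{der}
\partial_\nu u=\partial_\nu u^*+\E\big(f'(u)\partial_\nu u\big),\qquad
\partial_\nu^2u=\partial_\nu^2u^*+\E\big(f'(u)\partial_\nu^2u+f''(u)(\partial_\nu u)^2\big),
\end{equation}
with $|f'(u)|=3u^2$ and $|f''(u)|=6|u|$. Lemma \ref{lemlin} gives $|\partial u|\preceq|t|^{-2}$. Then
$\E(|u||\partial u|^2)\preceq|t|^{-3}$ by \eqref{Eab}, and the same lemma gives
$|\partial^2u|\preceq|t|^{-3}$.

Now let $\zeta=\max(-\partial_\nu^2u,0)$. Where $u\ge0$, we have $f'(u)=3u^2$ and $f''(u)\ge0$. Where
$u<0$, both $f'(u)$ and $f''(u)$ are bounded, by \eqref{H}. Therefore
\[
\zeta\le C+C\,\E\big(|\partial^2u|+|\partial u|^2\big)+\E(3u^2\zeta).
\]
The second term is $\preceq|t|^{-2}$, by \eqref{Eab}. A third use of Lemma \ref{lemlin} gives
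$\zeta\preceq|t|^{-2}$, with constants independent of $\nu$.\qed

\pf{Proof of Proposition \ref{propmon}} Fix $\eps=1/10$, and let $\nu=(\xi,1)$ with $|\xi|\le1$. For
$X\in K\setminus\{0\}$, the half-line $X-b\nu$, $b\ge0$, stays in $K\setminus\{0\}$, and $u$ vanishes on it
for large $b$. Integrating Lemma \ref{lemconv} along it, we get $\partial_\nu u\ge-C|t|^{-1-\eps}$. A second
integration gives
\begin{equation}\label{almost}
u(X)\ge u(X')-C|t|^{-\eps}\qquad\mbox{for all }X'\in K(X).
\end{equation}

By Corollary \ref{corloc}, for each large $s'$ there is a point $X'=(x',t')=e^{-s'}\omega'$ with
$u(X')\ge e^{s'}$ and $\dist(\omega',P)\le\eps s'+C_1$. Choose $s'$ so that
$e^{-(1+\eps)s'-C_1}=2|t|$. Then $|t'|-|x'|\ge2|t|\ge|t|+|x|$, so $X'\in K(X)$. For small $|t|$,
\eqref{almost} yields
\[
u(X)\ge c|t|^{-10/11},
\]
and the first estimate follows.

Next, take $b=|t|^{3/4}$. By Taylor's formula, Lemma \ref{lemconv} and (iii) of Corollary \ref{corloc},
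\[
b\,\partial_\nu u(X)\ge u(X)-u(X-b\nu)-Cb^2|t|^{-21/10}
\ge c|t|^{-10/11}-C|t|^{-33/40}-C|t|^{-3/5}.
\]
The first term dominates, and $10/11+3/4>3/2$. Hence $\partial_\nu u\ge|t|^{-3/2}$ for small $|t|$,
uniformly in $|\xi|\le1$. This is the second estimate.\qed

\section{Proofs of the main results}\label{sec5}

\subsection{The blow-up surface is spacelike}

For $t_1<0$ and $\nu\in\R^4$, we introduce
\[
u^{t_1}=u^*+\E\big(1_{t\le t_1}f(u)\big),\qquad
\phi_\nu^{t_1}=\partial_\nu u^*+\E\big(1_{t\le t_1}f'(u)\partial_\nu u\big).
\]
Let $K_\eta=K((0,\eta))$. By \eqref{H}, we have $K_\eta\cap\{t\le t_1\}\subset D$ for small $\eta\in(0,1)$.
The two functions above are then continuous on the compact set $K_\eta\cap\{t\ge t_1\}$, including beyond
the blow-up surface. On $D_1=D\cap K_\eta\cap\{t\ge t_1\}$, we have
\begin{equation}\label{restart}
u=u^{t_1}+\E\big(1_{t>t_1}f(u)\big),\qquad
\partial_\nu u=\phi_\nu^{t_1}+\E\big(1_{t>t_1}f'(u)\partial_\nu u\big).
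\end{equation}
We shall use the following comparison principle for continuous functions on $D_1$:
\begin{equation}\label{comp}
\zeta=\zeta_0+\E\big(1_{t>t_1}3u^2\zeta\big)\ \mbox{ and }\ \zeta_0\ge0
\qquad\Longrightarrow\qquad\zeta\ge\zeta_0 .
\end{equation}
It follows from Gronwall's lemma, applied to the negative part of $\zeta$ in each cone $K(X)$ with
$X\in D_1$.

\begin{prop}[The Caffarelli--Friedman condition near the vertex]\label{propCF}
There exist $t_1<0$, $\eta>0$ and $c>0$ such that, on $D_1$ and for all $\nu\in\R^4$,
\begin{equation}\label{cone}
u\ge1,\qquad\partial_tu\ge1+(1+c)|\nabla u|,\qquad\partial_\nu^2u\ge-C|\nu|^2\partial_tu .
\end{equation}
Moreover, on a ball $B$ centered at $0$, the function $T$ is semiconcave and $(1+c)^{-1}$-Lipschitz.
\end{prop}

\pf{Proof} Let $\nu=(\xi,1)$ with $|\xi|\le1$. By Proposition \ref{propmon}, both $f(u)$ and
$f'(u)\partial_\nu u$ are at least $|t|^{-9/4}$ on $K\setminus\{0\}$ near the origin. They are bounded on
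the rest of $K$. Keeping the contribution of $\lambda\in[|t_1|,2|t_1|]$, we find
\[
\min\big(u^{t_1},\phi_\nu^{t_1}\big)\ge c_0|t_1|^{-1/4}-C\qquad\mbox{on }K\cap\{t\ge t_1\},
\]
with $c_0>0$ and $C$ independent of small $t_1$. Fix $t_1$ so that the right-hand side is at least $2$. By
continuity and compactness, there exist $\eta>0$ and $c>0$ such that $u^{t_1}\ge1$ and
$\phi_\nu^{t_1}\ge1$ on $K_\eta\cap\{t\ge t_1\}$, for all $|\xi|\le1+c$.

By \eqref{restart}, $u$ cannot have a first zero in a cone $K(X)\cap\{t\ge t_1\}$ with $X\in D_1$. Hence
$u>0$, and then $u\ge1$, on $D_1$. In particular, $f'(u)=3u^2$ and $f''(u)>0$ there. Now \eqref{comp} gives
$\partial_\nu u\ge1$ for all $|\xi|\le1+c$, which is the second inequality in \eqref{cone}.

For the third, take any $\nu$ with $|\nu|=1$. By \eqref{der}, the function
$\zeta=\partial_\nu^2u+C\partial_tu$ satisfies the equation in \eqref{comp}. Here $\zeta_0$ is the sum of a
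function bounded uniformly in $\nu$, of $\E(1_{t>t_1}f''(u)(\partial_\nu u)^2)\ge0$, and of
$C\phi^{t_1}_{(0,1)}\ge C$. Thus $\zeta\ge0$ for large $C$.

Let $B=\{|x|\le\frac12\min(\eta,|t_1|)\}$. For $x\in B$, the segment $\{x\}\times[t_1,T(x))$ lies in $D_1$,
and $u$ increases to $+\infty$ on it. Indeed, if $u$ were bounded on this segment, monotonicity in causal
directions would make it bounded in the whole open backward cone of $(x,T(x))$.

For large $j$, the equation $u(x,T_j(x))=j$ therefore defines a $C^2$ function $T_j>t_1$ on $B$. By Dini's
theorem, $T_j\to T$ uniformly. For $|\xi|=1$ and $\nu=(\xi,\xi\cdot\nabla T_j)$, differentiation gives
\begin{equation}\label{level}
\nabla T_j=-\frac{\nabla u}{\partial_tu},\qquad
\partial_\xi^2T_j=-\frac{\partial_\nu^2u}{\partial_tu} .
\end{equation}
By \eqref{cone}, $|\nabla T_j|\le(1+c)^{-1}$ and $\partial_\xi^2T_j\le C$. We conclude by letting
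$j\to\infty$.\qed

\subsection{Convergence to one soliton and differentiability}\label{sub52}

\begin{prop}\label{propdiff}
There exists $d$ with $|d|<1$ such that $u_\ell(X)=\ell u(\ell X)$ converges to $U_d$ as $\ell\to0$, in
$C^1$ on compact subsets of $K\setminus\{0\}$. Moreover,
\begin{equation}\label{strict}
T(x)-T(x')=d\cdot(x-x')+o(|x-x'|)\qquad\mbox{as }x,x'\to0 .
\end{equation}
\end{prop}

\pf{Proof} We first obtain scale invariant bounds, then we identify the limit.

\step{Step 1: Compactness up to the light cone}
Let $x\in B$ and $t_1\le t<T(x)$. Proposition \ref{propbound}, with $Z=(x,t')$ and $t'\uparrow T(x)$, gives
$u\le C/(T(x)-t)$. Since $\partial_t^2u\ge-C\partial_tu$, we have
$\partial_tu(x,t')\ge C^{-1}\partial_tu(x,t)$ for $t\le t'<T(x)$. Integrating over the first half of this
interval, we get $\partial_tu\le C/(T(x)-t)^2$.

On $K$ near the origin, $T(x)-t\ge c|t|/(1+c)$. With \eqref{cone}, this proves the first two of the
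following bounds on $K\setminus\{0\}$:
\begin{equation}\label{typeI}
|u|\le C|t|^{-1},\qquad|\partial u|\le C|t|^{-2},\qquad|\partial^2u|\le C|t|^{-3}.
\end{equation}
The third follows from \eqref{der}, \eqref{Eab} and Lemma \ref{lemlin} with $a=3$ and $\eps=0$.

So every sequence $\ell_n\to0$ has a subsequence along which $u_{\ell_n}$ converges in $C^1$ on compact
subsets of $K\setminus\{0\}$. By \eqref{typeI}, $|v|\le C/\cosh r$. Hence the points given by (ii) of
Corollary \ref{corloc} stay in a compact set, and the limit is not zero. By Proposition \ref{proplim} and
\eqref{Ud}, it is $U_d$ for some $|d|<1$.

\step{Step 2: The direction of the gradient}
Fix $\eps>0$ and $|\xi|=1$, and let $\nu=(\xi,d\cdot\xi+\eps)$. Then
$\partial_\nu U_d=\eps\partial_tU_d>0$. Along the subsequence, and uniformly for $X\in K\cap\{t\ge-1\}$,
\[
\ell_n^2\,\phi_\nu^{-\ell_n}(\ell_nX)
=O(\ell_n^2)+\E\big(1_{t\le-1}f'(u_{\ell_n})\partial_\nu u_{\ell_n}\big)(X)
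\longrightarrow\E\big(1_{t\le-1}3U_d^2\partial_\nu U_d\big)(X),
\]
because the integrands are bounded by $C|t|^{-4}$. The limit has a positive minimum on this compact set.

Fix a large $n$. Then $\phi_\nu^{-\ell_n}>0$ on $K\cap\{t\ge-\ell_n\}$, and hence on
$K_{\eta'}\cap\{t\ge-\ell_n\}$ for some $\eta'\in(0,\eta)$. We apply \eqref{restart} and \eqref{comp} with
$(-\ell_n,\eta')$ in place of $(t_1,\eta)$. It follows that $\partial_\nu u>0$ in the intersection of $D$
with a neighborhood of the origin. Taking $\xi=\pm e_1,\pm e_2,\pm e_3$ and $\eps$ arbitrarily small, we
conclude that
\[
-\frac{\nabla u}{\partial_tu}\to d\qquad\mbox{as }X\to0\mbox{ in }D .
\]
This shows that $d$ does not depend on the subsequence, so the whole family $u_\ell$ converges. Combined
with \eqref{level} and the uniform convergence of $T_j$, it also gives \eqref{strict}.\qed

\subsection{Proof of Theorem \ref{th1}}\label{sub53}

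Move $(x_0,T(x_0))$ to the origin. We first check that \eqref{H} holds. The set $K\setminus D$ is compact
and contains the origin. Since $T$ is $1$-Lipschitz, each of its points satisfies $t=T(x)=-|x|$. Let
$X_1=(x_1,T(x_1))$ be one of them with the smallest time.

Then $K(X_1)\setminus\{X_1\}\subset D$, and $u$ is bounded from below on this set by continuity. So
\eqref{H} holds with vertex $X_1$. By Proposition \ref{propCF}, $T$ has Lipschitz constant less than $1$
near $x_1$. If $x_1\ne0$, the relations $T(x_1)=-|x_1|$ and $T(0)=0$ force $T$ to have slope $1$ along the
segment $[x_1,0]$, which is a contradiction. Hence $X_1=0$, and \eqref{H} holds.

Proposition \ref{propCF} now gives (iii), and shows that $T$ is semiconcave and $(1+c)^{-1}$-Lipschitz on
$B$. It also shows that $u$ is bounded from below in the backward cone of $(x,T(x))$ for each $x\in B$. All
the previous results thus apply at these points, and \eqref{strict} holds at each of them, with its own
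vector $d$. A function with this property on an open set is $C^1$. This proves (i).

Finally, $w_{x_0}(y,s)=u_\ell(y,-1)$ and $\partial_sw_{x_0}(y,s)=-\Lambda_0u_\ell(y,-1)$, with
$\ell=e^{-s}$. Since $U_d(y,-1)=\kappa(d,y)$ and $\Lambda_0U_d=0$, (ii) follows from Proposition
\ref{propdiff}.\qed

Theorem \ref{th2} and Corollary \ref{cor3} follow as explained in the introduction.

\subsection{Proof of Theorem \ref{th4}}

Here $u$ denotes the solution itself, without truncation. After a dilation and a translation in time, we
may assume that the data are given at $t=1$ and supported in $\{|x|\le1/4\}$. Then $t-|x|\ge3/4$ on the
support of $u$.

\medskip

(i) The conformal inversion
\[
\hat X=-\frac X{t^2-|x|^2},\qquad\hat u(\hat X)=(t^2-|x|^2)\,u(X)
\]
preserves the equation. It maps $\Omega=\{t^2-|x|^2\ge t>0\}$ onto $\Ko\cap\{\hat t\ge-1\}$. The part of
the support of $u$ outside $\Omega$ lies in $\{t\le9/8\}$. On the support, we have
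$|\hat t|+|\hat x|=1/(t-|x|)\le4/3$. So the Cauchy data of $\hat u$ at $\hat t=-1$ are smooth and supported
in $\{|\hat x|\le1/3\}$.

We extend these data by zero and consider the maximal solution, with blow-up time function $\hat T$
(possibly infinite). As $u$ is global, $\hat T(0)\ge0$. If $\hat T(0)>0$, then $\hat u$ is bounded on
$K\cap\{\hat t\ge-1\}$, which gives \eqref{scat}. If $\hat T(0)=0$, then Theorem \ref{th1} applies to
$\hat u$, which is nonnegative in the cone. Since
\[
t\,u(x,t)=\hat w_0\Big(-\frac xt,\ \log\frac{t^2-|x|^2}t\Big),
\]
we obtain \eqref{thr} with $d=-\nabla\hat T(0)$.

\medskip

(ii) We have $u^a\ge au_L\ge0$. Let $J$ be the set of $a\ge0$ for which $u^a$ is global, and let
$J_0\subset J$ be the subset where $\hat T(0)>0$. Clearly $0\in J_0$. The set $J_0$ is open in $[0,\infty)$,
by continuous dependence for $u^a$ on $\{t\le9/8\}$ and for $\hat u^a$ on $K\cap\{\hat t\ge-1\}$.

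Let $0<a<a'$ with $a'\in J$. The function $(a/a')u^{a'}$ is a supersolution of the integral equation for
$u^a$. By monotone iteration, $a\in J$ and $u^a\le(a/a')u^{a'}$. Now consider
\[
\limsup_{t-|x|\to\infty}(t^2-|x|^2)^{1/2}\,u(x,t).
\]
It equals $0$ under \eqref{scat} and $\sqrt2$ under \eqref{thr}. For $u^a$, it is at most $(a/a')\sqrt2$.
Therefore $a\in J_0$. With $a^*=\sup J>0$, we have shown that $[0,a^*)\subset J_0$.

Let $a\in J$ and $0\le\varphi\in C_c^\infty(\{t>1\})$. The equation gives
$\int(u^a\varphi)^3=\int u^a\,\Box(\varphi^3)\le C(\varphi)\int u^a\varphi$. By H\"older's inequality,
\begin{equation}\label{test}
\int(u^a\varphi)^3\le C(\varphi).
\end{equation}
Since $u^a\ge au_L$, this shows that $a^*<\infty$.

Suppose that $u^{a^*}$ blows up. By continuous dependence and Fatou's lemma, it satisfies \eqref{test},
with the integral taken over its domain. On the other hand, Theorem \ref{th2} shows that
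$(T(x)-t)u^{a^*}(x,t)$ has a positive limit as $t\uparrow T(x)$, for every $x$. The integral thus diverges if
$\varphi>0$ at a point of the blow-up surface. This contradiction gives $a^*\in J$. Since $J_0$ is open,
$a^*\notin J_0$, and \eqref{thr} holds for $u^{a^*}$.\qed

\appendix

\section{Exponential decay in regions where the solution is small}\label{appdec}

We prove Lemma \ref{lemdec}. The function $\varrho_n=\min(\varrho,n)$, $n\ge1$, satisfies the same
inequality as $\varrho$ along backward cones, and $N_n=\sup ze^{\beta\varrho_n}$ is finite. We have
\[
z^3\le Cz^2e^{-\beta\varrho_n}\ \mbox{ on }\{\varrho<0\},\qquad
z^3\le N_n\min(z,\delta)^2e^{-\beta\varrho_n}\ \mbox{ on }\{\varrho\ge0\}.
\]
We insert these bounds in the inequality for $z$ and use \eqref{sph}. With $C_1$ the constant in
\eqref{sph}, we get
\[
N_n\le C+C\int_0^\infty(1+r)e^{(\beta-1)r}dr
+N_n\int_0^\infty\min\big(\delta^2\sinh r,\ C_1(1+r)e^{-r}\big)e^{\beta r}dr .
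\]
By dominated convergence, the last integral is at most $1/2$ if $\delta=\delta(\beta)$ is small. Thus $N_n$
is bounded independently of $n$, and we let $n\to\infty$.\qed

\section{A Carleman estimate and unique continuation}\label{appuc}

We prove Lemma \ref{lemuc}. In this appendix, $\nabla=(\partial_s,\partial_r)$, and $\|\cdot\|$ is the
$L^2$ norm for $ds\,dr$ or $ds\,dr\,d\theta$.

\step{Step 1: The estimate for one spherical harmonic}
Let $W_k=k(k+1)/\sinh^2r$ and ${\cal P}_k=\partial_s^2-\partial_r^2+W_k$. Note that $-W_k'\ge2W_k\ge0$.
For $a\ge1/2$ and real $\phi\in C_c^\infty(\R\times(0,\infty))$, put
\[
\Gamma=e^{ar}{\cal P}_k(e^{-ar}\phi)=\partial_s^2\phi-\partial_r^2\phi+2a\partial_r\phi-a^2\phi+W_k\phi .
\]
We multiply by $\partial_r\phi$ and by $\phi$, and we integrate by parts:
\begin{align*}
2a\|\partial_r\phi\|^2+\int W_k\phi^2&\le\int\Gamma\,\partial_r\phi,\\
\|\partial_s\phi\|^2+a^2\|\phi\|^2&=\|\partial_r\phi\|^2+\int W_k\phi^2-\int\Gamma\phi .
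\end{align*}
The first line gives $\|\partial_r\phi\|\le\|\Gamma\|/(2a)$ and $\int W_k\phi^2\le\|\Gamma\|^2/(2a)$. The
second then gives $\|\nabla\phi\|^2+a^2\|\phi\|^2\le C\|\Gamma\|^2$, with an absolute constant $C$.

For $\eps\in(0,1)$, consider the weights
\[
\chi_0=\frac1{\cosh\eps s},\qquad\chi_n=\chi_0\,\frac{e^{\eps r}}{1+e^{\eps r}/n}\quad(n\ge1).
\]
They satisfy $|\nabla\chi_n|+|\nabla^2\chi_n|\le C\eps\chi_n$ for all $n\ge0$. Take
$\phi=\chi_ne^{ar}\varphi$, and fix $\eps$ small enough to absorb the commutator of ${\cal P}_k$ with
$\chi_n$. We obtain
\begin{equation}\label{carl}
\|\chi_ne^{ar}\nabla\varphi\|^2+a^2\|\chi_ne^{ar}\varphi\|^2\le C\|\chi_ne^{ar}{\cal P}_k\varphi\|^2,
\end{equation}
where $\eps$ and $C$ do not depend on $k$, $n\ge0$ or $a\ge1/2$. By truncation and mollification,
\eqref{carl} extends to every $\varphi$ which vanishes for small $r$ and for which both sides are finite.

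\step{Step 2: Decay faster than any exponential}
Fix $r_0>0$. Let $\tilde\psi$ be the product of $\psi$ with a smooth function of $r$ which equals $0$ for
$r\le r_0$ and $1$ for $r\ge2r_0$. Then
\[
\Big(\partial_s^2-\partial_r^2-\frac{\Delta_\theta}{\sinh^2r}\Big)\tilde\psi=q\tilde\psi+b,
\]
where $b$ is supported in $\{r_0\le r\le2r_0\}$. The local $H^1$ bound gives $\chi_0b\in L^2$. Define
\[
N(a)=\|\chi_0e^{ar}\nabla\tilde\psi\|^2+a^2\|\chi_0e^{ar}\tilde\psi\|^2 .
\]
By the hypothesis on $\psi_Y$, we may apply \eqref{carl} to each $\tilde\psi_Y$ with $a=1/2$ and $n=0$.
Summing over an orthonormal basis of spherical harmonics, we get
$N(1/2)\le C\|\chi_0e^{r/2}(q\tilde\psi+b)\|^2<\infty$.

Assume that $N(a)<\infty$. Since $\chi_n\le n\chi_0$, we may apply \eqref{carl} for each $n\ge1$ and sum over
the harmonics. The right-hand side is bounded uniformly in $n$, because $\chi_n|q|\le C\chi_0$. By monotone
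convergence, $N(a+\eps)<\infty$. Hence $N(a)$ is finite for all $a\ge1/2$.

\step{Step 3: Conclusion}
Using \eqref{carl} with $n=0$ once more, we find for all $a\ge1/2$
\[
a^2\|\chi_0e^{ar}\tilde\psi\|^2\le C\|q\|_{L^\infty}^2\|\chi_0e^{ar}\tilde\psi\|^2
+Ce^{4ar_0}\|\chi_0b\|^2 .
\]
Therefore $\|\chi_0e^{a(r-2r_0)}\tilde\psi\|\to0$ as $a\to\infty$, and $\psi=0$ for $r\ge2r_0$. As $r_0$ is
arbitrary, $\psi=0$.\qed

\end{document}
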